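# Nonlinear Kotani theory and typical skew products with one-dimensional fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a monotone one-parameter family of skew products over an arbitrary ergodic base, with $C^1$ circle diffeomorphisms as fiber maps. We prove a dichotomy for almost every parameter. Either the fiber dynamics is Morse–Smale, with finitely many attracting and repelling graphs, or there is a unique invariant measure over the base measure, and it has a square-integrable density. This extends Kotani's theorem from $SL(2,\mathbb R)$ to nonlinear cocycles. We deduce finiteness of physical measures without partial hyperbolicity, a nonlinear version of Herman's positivity theorem, and the existence of strange nonchaotic attractors for all irrational frequencies. We also settle two conjectures of Kleptsyn and Volk.

## 1. Introduction

### 1.1. Previous results

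What does a typical skew product with one-dimensional fibers look like? The best known answers require special structure in the base or in the fibers.

* **Hyperbolic base.** Kleptsyn and Volk [KV1] proved that a generic *step* skew product over a Markov shift, with interval fibers, has finitely many alternating attractors and repellers. Without the step condition, they proved that the nonwandering set typically has zero measure, and they conjectured an extension to general bases [KV2]. Viana and Yang [VY] proved generic finiteness of physical measures for *partially hyperbolic* skew products with circle fibers; see also [O, CP].
* **Projective fiber maps.** By Kotani theory [Ko, DS], a Schrödinger cocycle has, at almost every energy, either a positive exponent or an $L^2$ conjugacy to rotations. Avila and Krikorian [AK] extended this to monotone $SL(2,\mathbb R)$ families that are $C^{2+\varepsilon}$ in the parameter. These proofs complexify the parameter and use the Möbius action on the disc.
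* **No forcing.** For smooth families of circle diffeomorphisms, an analogous dichotomy follows from Herman–Yoccoz linearization and Tsujii's theorem [T] that Liouville parameters form a null set.
* **Nonlinear quasiperiodic forcing.** Multiscale analysis produces nonuniformly attracting graphs, assuming strong contraction and excluding parameters; see [J, Ra].

We describe almost every member of any monotone family, over any ergodic base.

### 1.2. The dichotomy

Let $T$ be an invertible ergodic measure-preserving map of a standard probability space $(\Omega,\mathbb P)$. Put $\mathbb T=\mathbb R/\mathbb Z$ and $m=\mathbb P\times\mathrm{Leb}$, and let $J$ be a compact interval.

A *monotone family* consists of maps $f_{t,\omega}:\mathbb R\to\mathbb R$, $t\in J$, that commute with $x\mapsto x+1$, are measurable in $\omega$, are $C^1$ in $(t,x)$, and satisfy
$$|f_{t,\omega}(0)|\le C,\qquad C^{-1}\le \partial_xf\le C,\qquad C^{-1}\le\partial_tf\le C. \tag{1}$$
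The basic example is $f_{t,\omega}=f_\omega+t$. On $\Omega\times\mathbb T$ write
$$F_t(\omega,x)=(T\omega,f_{t,\omega}x),\qquad F_t^k(\omega,x)=(T^k\omega,f^k_{t,\omega}x)\quad(k\in\mathbb Z).$$

An *invariant measure* means an $F_t$-invariant probability $\mu$ projecting to $\mathbb P$. Such measures exist [Ar, §1.5]. We write $\mu_\omega$ for the fiber measures. The exponent and the rotation number are
$$\lambda(\mu)=\int\log\partial_xf_{t,\omega}\,d\mu,\qquad \rho(t)=\int(f_{t,\omega}x-x)\,d\mu .$$
The function $\rho$ is independent of $\mu$ and nondecreasing (Lemma 1).

**Theorem A.** *For every monotone family and Lebesgue-almost every $t$, exactly one of the following holds.*

**(H)** *There are $p\ge1$ and measurable invariant families of $p$-point sets $A_\omega,R_\omega$, whose points alternate around the circle. For almost every $\omega$, the fiber Lyapunov exponent is negative on $A_\omega$ and positive on $R_\omega$. Every $x\notin R_\omega$ is attracted exponentially fast to the orbit of the point of $A_\omega$ in its component of $\mathbb T\setminus R_\omega$. There are finitely many ergodic invariant measures, each carried by $A$ or by $R$.*

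**(E)** *There is exactly one invariant measure. It has zero exponent and equals $h\,m$ for some $h\in L^2(m)$. Moreover,*
$$\rho'(t)=\int\frac{\partial_tf}{\partial_xf}\,h^2\,dm. \tag{2}$$

In case (E), the maps $x\mapsto\int_0^xh(\omega,y)\,dy$ semiconjugate $F_t$ to a cocycle of rotations. We do not claim that $h>0$ almost everywhere. The exceptional set of parameters can be uncountable (§7.3).

Theorem A contains the Kotani–Avila–Krikorian dichotomy, with only $C^1$ dependence on the parameter. Indeed, for a projective cocycle in case (E), let $B_\omega\in SL(2,\mathbb R)$ move the conformal barycenter of $\mu_\omega$ to the origin. Then $B$ conjugates the cocycle to rotations. An arc of length $O(\|B_\omega\|^{-2})$ has $\mu_\omega$-mass at least $1/3$, so $\|B_\omega\|^2\lesssim\|h(\omega,\cdot)\|_2^2$.

### 1.3. Consequences

The *basin* of a measure is the set of points whose empirical measures converge to it. A measure is *physical* if its basin has positive volume. Palis [P] conjectured that typical systems have finitely many physical measures, whose basins cover almost every point.

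**Theorem B.** *For every monotone family, the following hold for almost every $t$.*

1. *If $T$ is a homeomorphism of a compact metric space and the maps $F_t$ are continuous, then the basins of finitely many ergodic measures cover $m$-almost every point.*
2. *If $T$ is a $C^2$ Axiom A diffeomorphism of a closed manifold and $(t,\omega,x)\mapsto f_{t,\omega}x\in\mathbb T$ is $C^1$, then $F_t$ has finitely many physical measures, and their basins cover Lebesgue-almost every point.*

No domination between base and fiber is assumed. Part 1 applies, for instance, over every ergodic volume-preserving diffeomorphism.

For a single cocycle $(f_\omega)$ define
$$\kappa(f)=\int_\Omega\Big(\int_0^1\frac{2f'_\omega}{1+f'_\omega}\,dx\Big)^{-1}d\mathbb P .$$
By Jensen's inequality, $\kappa>1$ unless almost every $f_\omega$ is a rotation. For the projective action of matrices $M_\omega\in SL(2,\mathbb R)$, it is the mean of $(\|M_\omega\|+\|M_\omega\|^{-1})/2$, the quantity in Herman's inequality [H].

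**Theorem C.** *For a monotone family $f_\omega+t$, the set of $t\in[0,1]$ satisfying (H) has measure at least $1-1/\kappa(f)$.*

For example, take the forced Arnold family $x+t+V(\omega)+\frac a{2\pi}\sin2\pi x$, with $0<a<1$. It satisfies (H) on a parameter set of measure at least $a^2/8$, whatever the base and the forcing $V$.

A *twist skew product* is a map $F(\omega,x)=(\omega+\alpha,f(\omega,x))$ of $\mathbb T^2$, where $f\in C^1(\mathbb R^2)$ and, for some integer $\ell\ge1$,
$$f(\omega,x+1)=f(\omega,x)+1,\quad f(\omega+1,x)=f(\omega,x)+\ell,\quad \partial_xf>0,\quad\partial_\omega f>0 .$$

**Theorem D.** *A twist skew product with $\kappa(f)\min\partial_\omega f>\ell$ satisfies (H) for every irrational $\alpha$. In particular, this holds for*
$$(\omega,x)\mapsto(\omega+\alpha,\ g(x)+\omega)$$
*whenever $g$ is an orientation-preserving $C^1$ circle diffeomorphism other than a rotation.*

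*More generally, there is a $C^1$-open and $C^r$-dense ($1\le r\le\infty$) set of twist skew products $(\alpha,f)$ in which (H) holds whenever $\alpha$ is irrational. In all these cases, $\omega\mapsto A_\omega$ is not almost everywhere equal to a continuous $p$-point-valued map.*

Thus $A$ is a strange nonchaotic attractor. Hunt and Ott [HO] proposed such maps as a robust source of these attractors. To my knowledge, results for all irrational frequencies were previously proved only in the projective case [H, AK].

Finally, let the fiber be $I=[0,1]$. An *invariant graph* is a bounded measurable function $\phi$ with $f_\omega\phi(\omega)=\phi(T\omega)$ almost everywhere, considered modulo null sets. It is *attracting* or *repelling* if $\lambda(\phi)=\int\log f'_\omega(\phi(\omega))\,d\mathbb P$ is negative or positive, respectively.

**Theorem E.**

1. *Let $f_{t,\omega}:I\to I$ be measurable in $\omega$, be $C^1$ in $(t,x)$, and satisfy (1). For almost every $t$ there are finitely many invariant graphs. They are alternately attracting and repelling, and the two extreme ones are attracting. In almost every fiber, every point off the repelling graphs converges exponentially to an attracting graph.*
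2. *Let $T$ be a homeomorphism of a compact metric space, and let $\mathbb P$ have full support. Let $f_{t,\omega}:I\to I$ be increasing $C^1$ embeddings, continuous in $\omega$ in the $C^1$ topology, with $f_{t,\omega}<f_{s,\omega}$ for $t<s$. Then, for all but countably many $t$, the nonwandering set of $F_t$ has zero $m$-measure.*

Part 1 extends the Morse–Smale picture of [KV1] to arbitrary bases. Part 2 proves the general-base conjecture of [KV2, §4] for the nonwandering set, without assuming dense periodic orbits. That conjecture was stated for the larger "anchored set". In §7.3 we show that this form is false, and that the Hausdorff dimension conjecture of [KV2] is false too.

### 1.4. Method

Orbits of $F_s$ overtake orbits of $F_t$ with frequency $\rho(s)-\rho(t)$. This is a form of the increment formula of Duarte, Gorodetski and Kleptsyn [DGK]. Where $\rho$ is differentiable, it bounds the correlation between invariant measures of $F_t$ and $F_s$ at scale $|s-t|$.

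We read this bound as a conical energy estimate in the $(t,x)$-plane. We then average over projections, as in Kaufman's proof of Marstrand's theorem [Ka]; compare Chang and Tolsa [CT]. The average leaves a diagonal term. The key point is that this term vanishes when the exponent is zero.

## 2. Counting crossings

Let $\mathcal M$ be the set of probabilities on $\Omega\times\mathbb T$ projecting to $\mathbb P$. For $\mu,\nu\in\mathcal M$, let $\mu\otimes\nu=\int\mu_\omega\times\nu_\omega\,d\mathbb P$ be their fiber product on $\Omega\times\mathbb T^2$. Put
$$Q(\mu,\nu;r)=(\mu\otimes\nu)\{(\omega,x,y):\operatorname{dist}(x,y)\le r\}.$$

In this section $\mu_t,\mu_s$ are arbitrary invariant measures of $F_t,F_s$. Since $T$ is invertible, their fiber measures are equivariant. Hence $\mu_t\otimes\mu_s$ is invariant under
$$G(\omega,x,y)=(T\omega,f_{t,\omega}x,f_{s,\omega}y).$$
For lifts $x,y\in\mathbb R$ define
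$$\Delta_k=f^k_{s,\omega}y-f^k_{t,\omega}x,\qquad N=\lfloor\Delta_1\rfloor-\lfloor\Delta_0\rfloor .$$
The function $N$ does not depend on the lifts, and $N\circ G^k=\lfloor\Delta_{k+1}\rfloor-\lfloor\Delta_k\rfloor$. By monotonicity, $N\ge0$ if $s\ge t$, and $N\le0$ if $s\le t$.

**Lemma 1** (cf. [DGK]). $\displaystyle\int N\,d(\mu_t\otimes\mu_s)=\rho(s)-\rho(t)$.

*Proof.* Let $w$ be the fractional part of $y-x$. Then
$$N=(f_{s,\omega}y-y)-(f_{t,\omega}x-x)+w-w\circ G.$$
Integrate. The case $s=t$ shows that $\rho$ is well defined, and the case $s>t$ shows that it is nondecreasing. ∎

Fix $c=1/(2C^2)$.

**Lemma 2.** *If $s\ne t$, then $Q(\mu_t,\mu_s;c|s-t|)\le2|\rho(s)-\rho(t)|$.*

*Proof.* By symmetry assume $\varepsilon=s-t>0$. Choose lifts with $|y-x|\le c\varepsilon$.

If $y<x$, then $\Delta_1\ge\varepsilon/C-Cc\varepsilon>0>\Delta_0$. So $N\ge1$.

If $y\ge x$, then $f_{s,T^{-1}\omega}(f^{-1}_{t,\omega}x)\ge x+\varepsilon/C>y$. So $\Delta_{-1}<0\le\Delta_0$, and $N\circ G^{-1}\ge1$.

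Thus the indicator of the event is at most $N+N\circ G^{-1}$. Apply Lemma 1. ∎

**Lemma 3.** *Suppose $\mu_t$ is ergodic, $\lambda(\mu_t)=0$, and $\rho$ is continuous at $t$. Then, for every $K>0$ and every choice of the invariant measures $\mu_s$,*
$$\lim_{s\to t,\ s\ne t}Q(\mu_t,\mu_s;K|s-t|)=0 .$$

*Proof.* For $z=(\omega,x)$ and $k\in\mathbb Z$, put
$$a_k(z)=\partial_xf^k_{t,\omega}(x),\qquad b(z)=\partial_tf_{t,\omega}(x),\qquad S_k(z)=\partial_tf^k_{t,\omega}(x)/a_k(z).$$
For $n\ge1$ the chain rule gives
$$S_n=\sum_{j=0}^{n-1}\frac{b\circ F_t^j}{a_{j+1}},\qquad S_{-n}=-\sum_{j=-n}^{-1}\frac{b\circ F_t^j}{a_{j+1}} .$$

Atkinson's theorem [At] states that Birkhoff sums of a mean-zero integrable function over an ergodic system almost surely return infinitely often to every neighborhood of $0$. Apply it to $\log a_1$ over $F_t$ and to $\log a_{-1}$ over $F_t^{-1}$. It shows that $a_k\le2$ for infinitely many $k$ of each sign. Since $b\ge1/C$,
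$$S_n\to+\infty,\qquad S_{-n}\to-\infty\qquad\mu_t\text{-almost everywhere}. \tag{3}$$

Write $y=x+u(s-t)$. For fixed $z$ and $k$, differentiability gives
$$\frac{\Delta_k}{s-t}\longrightarrow a_k(z)\,(u+S_k(z))\quad\text{as }s\to t,\ \text{uniformly in }|u|\le K. \tag{4}$$

Let $Y_n=\{S_n>K,\ S_{-n}<-K\}$. Let $Y_{n,s}$ be the set of $z$ for which $\Delta_n\Delta_{-n}<0$ for all $|u|\le K$. By (4), each point of $Y_n$ belongs to $Y_{n,s}$ for all $s\neq t$ close enough to $t$.

If $\Delta_n\Delta_{-n}<0$, then $\sum_{k=-n}^{n-1}|N\circ G^k|\ge1$. Since $N$ has constant sign, Lemma 1 gives
$$Q(\mu_t,\mu_s;K|s-t|)\le\mu_t(Y_{n,s}^c)+2n|\rho(s)-\rho(t)|.$$
The upper limit as $s\to t$ is therefore at most $\mu_t(Y_n^c)$. By (3), this tends to $0$ as $n\to\infty$. ∎

## 3. Zero exponent forces absolute continuity

A *test function* is a bounded measurable function on $\Omega\times\mathbb T$ that is continuous in $x$. Convergence against test functions makes $\mathcal M$ compact and metrizable: it is a weak-* closed subset of the unit ball in the dual of the separable space $L^1(\Omega;C(\mathbb T))$. Fiber measures can be chosen jointly measurable in $(\mu,\omega)$.

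Put $\|\nu\|=\|h\|_{L^2(m)}$ if $\nu=h\,m$, and $\|\nu\|=\infty$ if $\nu$ is not absolutely continuous. This is the supremum of $\int\varphi\,d\nu$ over test functions with $\|\varphi\|_{L^2(m)}\le1$. Hence it is lower semicontinuous on $\mathcal M$.

The measures with densities $\nu_\omega([x,x+r])/r$ converge to $\nu$ as $r\to0$. By Fubini's theorem, their squared norms are at most $Q(\nu,\nu;r)/r$. Therefore
$$\|\nu\|^2\le\liminf_{r\to0}\frac{Q(\nu,\nu;r)}r. \tag{5}$$

Let $Z$ be the set of $t$ for which $F_t$ has an ergodic invariant measure with zero exponent.

**Proposition 4.** *The set $Z$ is Lebesgue measurable. There is a measurable choice of ergodic zero-exponent measures $\mu_t$, $t\in Z$, such that $\|\mu_t\|<\infty$ for almost every $t\in Z$.*

*Proof.* **Step 1: selection.** The set of pairs $(t,\mu)$ with $\mu$ invariant under $F_t$ is compact, and $\lambda$ is continuous on it. Since $\mathbb P$ is ergodic, the non-ergodic measures are exactly the midpoints of two distinct invariant measures. The corresponding pairs form a $\sigma$-compact set.

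Thus $Z$ is the projection of a Borel set. By the Jankov–von Neumann theorem [Ke, 18.1], it is Lebesgue measurable and admits a Lebesgue measurable selection $t\mapsto\mu_t$.

The monotone function $\rho$ is differentiable almost everywhere. By this fact and Lusin's theorem, almost all of $Z$ is covered by countably many compact sets $E\subset Z$ with the following properties. The map $t\mapsto\mu_t$ is continuous on $E$, and for some $L=L(E)$,
$$|\rho(s)-\rho(t)|\le L|s-t|\qquad(t\in E,\ s\in J).$$
Fix such an $E$, and fix $t_0$ in the support of $\mathrm{Leb}|_E$. It suffices to prove that $\|\mu_{t_0}\|^2\le4L/c$.

**Step 2: sheared averages.** Let $B=E\cap[t_0-\eta,t_0+\eta]$, where $0<\eta<1/2$. For $|\theta|\le c/2$, define $\nu^\theta\in\mathcal M$ by
$$\int\varphi\,d\nu^\theta=\frac1{|B|}\int_B\int\varphi\big(\omega,x-\theta(t-t_0)\big)\,d\mu_t\,dt .$$
Then
$$\int_{-c/2}^{c/2}\frac{Q(\nu^\theta,\nu^\theta;r)}r\,d\theta=\frac1{|B|^2}\iint_{B^2}\int\frac{|\Theta|}r\,d(\mu_t\otimes\mu_s)\,ds\,dt, \tag{6}$$
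where
$$\Theta=\{\theta\in[-c/2,c/2]:\operatorname{dist}(y-x,\theta(s-t))\le r\}.$$
We have $|\Theta|\le\min(c,\,2r/|s-t|)$. Also, $\Theta$ is empty unless $\operatorname{dist}(x,y)\le r+c|s-t|/2$.

Suppose $|s-t|\ge2r/c$. Then $\Theta\ne\emptyset$ forces $\operatorname{dist}(x,y)\le c|s-t|$. By Lemma 2, the inner integral in (6) is at most
$$\frac2{|s-t|}\,Q(\mu_t,\mu_s;c|s-t|)\le4L .$$

Suppose $|s-t|<2r/c$. Then $\Theta\neq\emptyset$ forces $\operatorname{dist}(x,y)\le2r$. Substituting $s=t+ru$, these pairs contribute at most
$$\frac c{|B|^2}\int_B\int_{|u|<2/c}\mathbf 1_B(t+ru)\,Q(\mu_t,\mu_{t+ru};2r)\,du\,dt .$$
For fixed $t$ and $u\ne0$, the integrand tends to $0$ as $r\to0$, by Lemma 3 with $K=2/|u|$. It is bounded by $1$, so this contribution tends to $0$.

Now (5) and Fatou's lemma give
$$\int_{-c/2}^{c/2}\|\nu^\theta\|^2\,d\theta\le4L .$$

**Step 3: localization.** For each $\eta$, choose $\theta$ with $\|\nu^\theta\|^2\le4L/c$. As $\eta\to0$, these measures converge to $\mu_{t_0}$, because $t\mapsto\mu_t$ is continuous on $E$ and the translations have size at most $c\eta$. Lower semicontinuity gives $\|\mu_{t_0}\|^2\le4L/c$. ∎

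**Proposition 5.** *Almost every $t\in Z$ satisfies (E).*

*Proof.* **Uniqueness.** This part goes back to Furstenberg [F]. Let $\mu=\mu_t=h_t\,m$ be given by Proposition 4, and let $\mu'$ be any invariant measure. Put
$$D_\omega(x,y)=(\mu_\omega-\mu'_\omega)((x,y]),$$
where $(x,y]$ is a positively oriented arc. The signed measure has total mass zero, so $D_\omega(x,y)+D_\omega(y,w)=D_\omega(x,w)$.

The function $\psi(\omega,y)=\int D_\omega(x,y)\,d\mu_\omega(x)$ is $F_t$-invariant, hence $\mu$-almost everywhere constant. Therefore $D_\omega(x,y)=\psi(\omega,y)-\psi(\omega,x)=0$ for all $x,y$ in a set of full $\mu_\omega$-measure.

Since $\mu_\omega$ has no atoms, every arc of positive $\mu_\omega$-measure contains arcs with such endpoints and nearly the same measure. Hence $\mu'_\omega\ge\mu_\omega$ on all arcs. Taking complements gives $\mu'=\mu$.

**Formula (2).** The map $t\mapsto h_t\in L^2(m)$ is weakly measurable, hence measurable, since $L^2(m)$ is separable. By Lusin's theorem, for almost every $t\in Z$ there is a sequence $s\to t$, $s\ne t$, along which $h_s\to h_t$ in $L^2$. We may also assume that $\rho'(t)$ exists.

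Define $y'$ by $f_{t,\omega}y'=f_{s,\omega}y$. Then $N=\lfloor y'-x\rfloor-\lfloor y-x\rfloor$, and Lemma 1 becomes
$$\frac{\rho(s)-\rho(t)}{s-t}=\int h_s(\omega,y)\Big[\frac1{s-t}\int_y^{y'}h_t(\omega,x)\,dx\Big]dm(\omega,y).$$
The quotient $(y'-y)/(s-t)$ is bounded by $C^2$ and tends to $\partial_tf/\partial_xf$. The bracket differs from $h_t(\omega,y)(y'-y)/(s-t)$ by at most
$$\frac1{|s-t|}\int_{|v|\le C^2|s-t|}|h_t(\omega,y+v)-h_t(\omega,y)|\,dv .$$
This tends to $0$ in $L^2(m)$, by continuity of translations. So the bracket converges in $L^2$ to $h_t\,\partial_tf/\partial_xf$, and (2) follows. ∎

## 4. Nonzero exponents: end of the proof of Theorem A

Consider a measurable cocycle of increasing $C^1$ diffeomorphisms $g_\omega$ of $\mathbb R$, with $C^{-1}\le g'_\omega\le C$, over an invertible ergodic base. We use two standard facts.

**(G1)** Two distinct invariant graphs are strictly ordered almost everywhere. Along almost every orbit, their distance does not tend to zero in either time direction. This follows from ergodicity and Poincaré recurrence.

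**(G2)** If $\phi$ is attracting, there are $\chi,\delta>0$ and a measurable $M(\omega)\ge1$ such that
$$|g^n_\omega x-\phi(T^n\omega)|\le M(\omega)e^{-\chi n}|x-\phi(\omega)|\quad\text{for }n\ge0,\ |x-\phi(\omega)|\le\delta/M(\omega).$$
The same holds in backward time for a repelling graph. To see this, put $L(\omega)=\max_{|x-\phi(\omega)|\le\delta}g'_\omega(x)$. By dominated convergence, $\int\log L<0$ for small $\delta$. Apply Birkhoff's theorem and induct on $n$.

**Lemma 6.** *Let $\phi_-\le\phi_+$ be invariant graphs. Suppose every invariant graph $\phi$ with $\phi_-\le\phi\le\phi_+$ has nonzero exponent. Then there are finitely many such graphs, and they are alternately attracting and repelling. In almost every fiber, every point strictly between two consecutive graphs converges exponentially to the attracting one in forward time, and to the repelling one in backward time.*

*Proof.* If there were infinitely many graphs, there would be a strictly monotone sequence $\phi_k$ of them. Its limit $\phi$ is an invariant graph, so it has nonzero exponent. For almost every $\omega$, some $\phi_k(\omega)$ lies in the neighborhood of $\phi(\omega)$ given by (G2). This contradicts (G1).

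Let $\phi<\psi$ be consecutive, with $\phi$ attracting. The points in the fiber over $\omega$ that converge exponentially to $\phi$ form an interval. Its upper endpoint $\beta(\omega)$ is an invariant graph. By (G2) and (G1), $\phi<\beta\le\psi$, so $\beta=\psi$. The graph $\psi$ cannot also be attracting, since some points would then converge to both graphs, contradicting (G1).

The remaining assertions follow by reversing time or orientation. ∎

**Proof of Theorem A.** The alternatives exclude each other. By Proposition 5, it remains to show that every $t\notin Z$ satisfies (H).

Choose an ergodic invariant measure $\mu$, and take $(\Omega\times\mathbb T,\mu,F_t)$ as a new base. For $z=(\omega,x)$ put
$$g_z(u)=f_{t,\omega}(x+u)-f_{t,\omega}(x).$$
The constants $0$ and $1$ are invariant graphs with the same exponent. For any invariant graph $\phi$, the map $z\mapsto(\omega,x+\phi(z))$ sends $\mu$ to an ergodic invariant measure of $F_t$ with exponent $\lambda(\phi)$. Since $t\notin Z$, Lemma 6 applies between $0$ and $1$.

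There are therefore $2p$ graphs with values in $[0,1)$, for some $p\ge1$. For $\mu$-almost every $z$, the points $x+\phi(z)$ form attracting and repelling $p$-point sets with the dynamics described in (H).

These sets depend only on $\omega$. Indeed, by Lemma 6 and (G1), the repelling set consists exactly of the points having no neighborhood whose forward images shrink to zero length. The attracting set has the same description in backward time. Call these invariant sets $R_\omega$ and $A_\omega$.

By Poincaré recurrence, every invariant measure is carried by $A\cup R$. Distinct ergodic measures are mutually singular, so there are at most $2p$ of them. ∎

## 5. Physical measures: proof of Theorem B

**Part 1.** In case (E), let $\omega$ be generic for $\mathbb P$. Every limit of the empirical measures of $(\omega,x)$ is invariant and projects to $\mathbb P$. So it is the unique invariant measure.

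In case (H), for almost every $\omega$, each point of $A_\omega$ is generic for one of the finitely many ergodic measures. Every $x\notin R_\omega$ is asymptotic to such a point.

**Part 2.** We use the Sinai–Ruelle–Bowen theory [B, Ru], with absolute continuity of the stable lamination, in the following form. The map $T$ has finitely many ergodic SRB measures. If a set has full measure for each of them, then Lebesgue-almost every point lies on the stable manifold of a point of that set.

Take $t$ for which Theorem A holds over each SRB measure, and drop $t$ from the notation. Fix one such measure $\mathbb P$, a $\mathbb P$-typical point $\omega$, and $\omega'\in W^s(\omega)$. It suffices to show that, for almost every $x$, the point $(\omega',x)$ is generic for one of the ergodic measures over $\mathbb P$. In case (E), the argument of Part 1 applies. Assume (H).

Put $x_n=f^n_{\omega'}x$. For some $\gamma>0$ depending only on $T$, and some $D=D(\omega,\omega')$,
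$$\operatorname{dist}(x_{n+1},f_{T^n\omega}x_n)\le De^{-\gamma n}.$$

*A capture criterion.* For $z=(\xi,y)$ let $L(z)=\max_{|v-y|\le\delta}f'_\xi(v)$, and let $L_k=\prod_{j<k}L\circ F^j$. Choose $\delta$ so small that $\frac1k\log L_k$ has a negative limit at all points of $A$ over almost every $\xi$. At these points,
$$u_k:=L_k\Big(1+\sum_{j<k}e^{-\gamma j}/L_{j+1}\Big)\longrightarrow0 .$$
Put $\eta(\xi)=\delta/\max_{y\in A_\xi}\sup_{k\ge0}u_k(\xi,y)>0$. Suppose that, for some $n$,
$$\operatorname{dist}(x_n,A_{T^n\omega})+De^{-\gamma n}\le\eta(T^n\omega). \tag{7}$$
Let $z$ be the point of $A$ over $T^n\omega$ nearest to $x_n$. Let $d_k$ be the fiber distance from $x_{n+k}$ to $F^kz$. As long as $d_k\le\delta$, we have $d_{k+1}\le L(F^kz)d_k+De^{-\gamma(n+k)}$. By induction,
$$d_k\le(d_0+De^{-\gamma n})\,u_k(z)\le\delta\quad\text{for all }k.$$
So $d_k\to0$, and $(\omega',x)$ is generic for the same measure as $z$.

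*The criterion holds for almost every $x$.* Since $\int_0^1(f^n_{\omega'})'\,dx=1$, the Borel–Cantelli lemma gives
$$\limsup\tfrac1n\log(f^n_{\omega'})'(x)\le0$$
for almost every $x$. Fix such an $x$, and let $\mu$ be a limit of its empirical measures. Then $\mu$ is invariant, projects to $\mathbb P$, and has $\lambda(\mu)\le0$. Hence $\mu(A)>0$. The measure $\mu$ is also a limit of the empirical measures of the sequence $(T^n\omega,x_n)$.

By Lusin's theorem, fix in advance compact sets $\Lambda_i$ with $\mathbb P(\Lambda_i)\to1$, on which $\xi\mapsto A_\xi$ and $\eta>0$ are continuous. The typical point $\omega$ visits each $\Lambda_i$ with frequency $\mathbb P(\Lambda_i)$. The set
$$U_i=\{(\xi,y):\xi\notin\Lambda_i\ \text{ or }\ \operatorname{dist}(y,A_\xi)<\eta(\xi)/2\}$$
is open, and $\mu(U_i)>\mathbb P(\Lambda_i^c)$ for large $i$. So there are infinitely many $n$ with $T^n\omega\in\Lambda_i$ and $\operatorname{dist}(x_n,A_{T^n\omega})<\eta(T^n\omega)/2$. Since $\min_{\Lambda_i}\eta>0$, all large such $n$ satisfy (7). ∎

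## 6. Proofs of Theorems C and D

**Lemma 7.** *If $h\,m$ is invariant under a cocycle $(f_\omega)$ and $h\in L^2(m)$, then*
$$\int h^2/f'_\omega\,dm=\int h^2\,dm\ge\kappa(f).$$

*Proof.* Invariance means $h(T\omega,f_\omega x)f'_\omega(x)=h(\omega,x)$. A change of variables gives the equality. Both integrals therefore equal $\int\frac{1+f'_\omega}{2f'_\omega}h^2\,dm$. In each fiber, the Cauchy–Schwarz inequality gives
$$1=\Big(\int h\,dx\Big)^2\le\int\frac{1+f'_\omega}{2f'_\omega}h^2\,dx\cdot\int\frac{2f'_\omega}{1+f'_\omega}\,dx .$$
Divide by the last factor and integrate over $\omega$. ∎

**Proof of Theorem C.** By (2) and Lemma 7, $\rho'\ge\kappa$ at parameters of type (E). Since $\int_0^1\rho'\le\rho(1)-\rho(0)=1$, these parameters have measure at most $1/\kappa$. Apply Theorem A. ∎

**Proof of Theorem D.** Let $\alpha$ be irrational. Following [AK], we use the phase as a parameter: put $f_{t,\omega}=f(\omega+t,\cdot)$ for $\omega\in[0,1)$. This is a monotone family, and each $F_t$ is conjugate to $F$ by a translation of the base.

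Given an invariant measure $\mu$ of $F$, put $D(\omega)=\int(f(\omega,x)-x)\,d\mu_\omega(x)$ for $\omega\in\mathbb R$. Then $D(\omega+1)=D(\omega)+\ell$, so
$$\rho(t)=\int_t^{t+1}D=\rho(0)+\ell t.$$
Apply Theorem A at one typical $t$, and use Lemma 7. Either $F$ satisfies (H), or it has an invariant density $h$ with
$$\kappa(f)\le\|h\|_2^2\le\ell/\min\partial_\omega f. \tag{8}$$
This proves the first assertion. For $f=g(x)+\omega$ we have $\partial_\omega f=\ell=1$, and $\kappa>1$ unless $g$ is a rotation.

Now allow all $\alpha$. Let $\mathcal E$ be the set of twist skew products having an invariant probability density, with Lebesgue marginal on the base, that satisfies the upper bound in (8). By weak compactness in $L^2$, the set $\mathcal E$ is $C^1$-closed. Outside $\mathcal E$, irrationality of $\alpha$ implies (H).

The complement of $\mathcal E$ is $C^r$-dense. First make $\alpha$ rational. Then perturb $f$ near $\omega=0$ so that the return map of that fiber is Morse–Smale. Nearby return maps are also Morse–Smale, so those fibers contain only finitely many recurrent points. Poincaré recurrence then excludes an invariant density with Lebesgue marginal.

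Finally, suppose $A_\omega$ agreed almost everywhere with a continuous $p$-point-valued map. Its graph would be an invariant finite union of disjoint closed curves. These curves all have the same homology class $(q,j)$, with $q\ge1$. But $F$ sends this class to $(q,j+\ell q)$, a contradiction. ∎

## 7. Interval fibers

We begin with an ordering property valid in both parts of Theorem E. Let $t<s$ and $\varepsilon=\inf(f_s-f_t)>0$. Let $C\ge1$ be a Lipschitz constant for the maps $f_{t,\omega}$. If $\phi,\psi$ are invariant graphs of $F_t,F_s$ respectively, then
$$\psi\ge\phi+\varepsilon/C\ \text{ a.e.}\qquad\text{or}\qquad\psi\le\phi-\varepsilon/C\ \text{ a.e.} \tag{9}$$
Indeed, the set $\{\psi\ge\phi\}$ is forward invariant, so it has measure $0$ or $1$. If it has measure $1$, one iteration gives $\psi\ge\phi+\varepsilon$. Otherwise $f_t\psi+\varepsilon\le f_s\psi<f_t\phi$, which gives the second alternative.

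### 7.1. Proof of Theorem E(1)

Consider parameters in the interior of $J$. By (1), for each of them $f_{t,\omega}(I)\subset[\delta,1-\delta]$ for some $\delta>0$.

Let $\Xi$ be the set of means $\int\phi\,d\mathbb P$ of all invariant graphs for all these parameters. By (9), the parameter is a Lipschitz function $\tau$ of the mean.

Suppose $\phi$ is a graph for $t$ with $\lambda(\phi)=0$. Let $\psi_k$ be graphs for parameters $s_k\to t$, $s_k\neq t$. We claim that
$$|\psi_k-\phi|/|s_k-t|\to\infty\quad\text{almost everywhere}.$$
Otherwise, at a typical $\omega$, a subsequence of these quotients is bounded. By (3) and (4), applied to the measure carried by $\phi$, some $\psi_k-\phi$ then takes both signs along the orbit of $\omega$. This contradicts (9).

By Fatou's lemma, $\tau(\xi')-\tau(\xi)=o(|\xi'-\xi|)$ at $\xi=\int\phi\,d\mathbb P$, for $\xi'\in\Xi$. Extend $\tau$ to a Lipschitz function on $\mathbb R$. Its derivative vanishes at almost every such $\xi$, so these points have null image. Thus, for almost every $t$, no invariant graph has zero exponent.

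Fix such a $t$. The least and greatest invariant graphs are the monotone limits
$$\phi_-(\omega)=\lim f^n_{T^{-n}\omega}(0),\qquad\phi_+(\omega)=\lim f^n_{T^{-n}\omega}(1).$$
Extend the fiber maps to $C^1$ diffeomorphisms of $\mathbb R$, affine outside $I$. Lemma 6 describes the dynamics between $\phi_-$ and $\phi_+$.

Points below $\phi_-$ have no complete backward orbit in $I$. By (G2), $\phi_-$ cannot be repelling, so it is attracting. Also, $\phi_-(T^n\omega)-f^n_\omega(0)\to0$ in probability. Hence the orbit of $0$ almost surely enters the neighborhood given by (G2). By monotonicity, all of $[0,\phi_-(\omega)]$ is attracted to $\phi_-$. The same argument applies to $\phi_+$. ∎

### 7.2. Proof of Theorem E(2)

For an invariant graph $\phi$, let $S$ be the support of the measure it carries. Put $\overline\phi(\omega)=\max S_\omega$ and $\underline\phi(\omega)=\min S_\omega$. These functions are defined and invariant everywhere. The function $\overline\phi$ is the least upper semicontinuous function that dominates $\phi$ almost everywhere. The function $\underline\phi$ has the symmetric property.

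**Step 1.** *For all but countably many parameters, every invariant graph satisfies $\underline\phi=\overline\phi$ almost everywhere.*

Let $\phi<\psi$ be graphs for different parameters. Apply (9) to $\overline\phi$ and $\psi$. If $\psi\le\overline\phi-\delta$ almost everywhere for some $\delta>0$, then $\phi\le\overline\phi-\delta$. This contradicts the minimality of $\overline\phi$. So $\overline\phi<\psi$ almost everywhere. The symmetric argument for the pair $\overline\phi<\psi$ gives $\overline\phi<\underline\psi$ almost everywhere.

Thus the open intervals $(\int\underline\phi,\int\overline\phi)$ belonging to different parameters are disjoint. Only countably many parameters can have a nonempty one.

**Step 2.** *If $t<s$, the nonwandering sets of $F_t$ and $F_s$ intersect in an $m$-null set.*

The family $(1-r)f_t+rf_s$, $r\in[0,1]$, satisfies (1). Choose a member $G$ with $0<r<1$ for which the conclusions of Theorem E(1) and of Step 1 hold. Its invariant graphs cut $\Omega\times I$ into finitely many strips.

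Consider a strip $\{\phi<x<\psi\}$ in which $\psi$ is attracting and $\phi$ is either repelling or the constant $0$. Let skew products act on functions through their graphs, and put
$$\overline\gamma_n=F_s^n\overline\phi,\qquad\underline\gamma_n=F_s^n\underline\phi,$$
where $\overline\phi=\underline\phi=0$ in the constant case. These functions are upper and lower semicontinuous, respectively, and they agree almost everywhere.

The fiber maps of $F_s$ strictly exceed those of $G$. So $\overline\gamma_{n+1}>\overline\gamma_n$ everywhere, and
$$\overline\gamma_{n+1}\ge G^n\min(\overline\gamma_1,\psi).$$
The right side tends to $\psi$ in probability. Hence $\lim\overline\gamma_n\ge\psi$ almost everywhere.

The open sets $W_n=\{\overline\gamma_n<x<\underline\gamma_{n+1}\}$ therefore cover almost all of the strip. Each is wandering for $F_s$, because $F_s^kW_n\subset\{\overline\gamma_{n+k}<x<\overline\gamma_{n+k+1}\}$.

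Symmetrically, in a strip with attracting lower boundary, almost every point is wandering for $F_t$. This proves Step 2.

Among sets with pairwise null intersections, only countably many can have positive measure. ∎

### 7.3. The two conjectures of Kleptsyn and Volk

In [KV2], a point *drifts* if it lies strictly between a continuous graph $\gamma$ and its image $F\gamma$, where $F\gamma>\gamma$ everywhere or $F\gamma<\gamma$ everywhere. The remaining points form the *anchored set*, which contains the nonwandering set. Kleptsyn and Volk conjectured that, for all but countably many parameters of a continuous monotone family, the anchored set has:

(i) less than full Hausdorff dimension, over a transitive subshift of finite type $\Sigma$;

(ii) zero measure, over any base with dense periodic orbits and a fully supported ergodic measure.

In both examples below, the fiber is rescaled to $[-10,10]$, and $g$ is an increasing smooth embedding of it into $[-8,8]$.

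**Counterexample to (i).** Let $\chi$ be smooth and $1$-periodic, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\frac34]$. Put
$$v(x)=\sum_{k\ge1}\varepsilon_k\chi(4^{k^2}x).$$
Choose $0<\varepsilon_{k+1}<\varepsilon_k/3$ so small that $v$ is smooth and $\|v\|_{C^1}<1/2$. Take $f_{t,\omega}=g+t$ for $|t|<1$, with $g(x)=x-v(x)$ on $[0,1]$.

Let $t=\sum e_k\varepsilon_k$ with $e_k\in\{0,1\}$. Then $g+t$ fixes every $x\in[0,1]$ whose base-$4$ digit in position $k^2+1$ is $2e_k$ for all $k$. These positions have density zero, so the fixed set has Hausdorff dimension $1$. The nonwandering set contains the product of $\Sigma$ with this fixed set. It therefore has full dimension for uncountably many $t$.

The circle family $x+t-v(x)$ shows in the same way that the exceptional set in Theorem A can be uncountable.

**Counterexample to (ii).** Glue together the two fixed points of the shift $\sigma$ on $\{0,1\}^{\mathbb Z}$, and use the uniform Bernoulli measure. Take $g(x)=x+\frac1{10}\sin2\pi x$ on $[-5,5]$, and put
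$$f_{t,\omega}(x)=g(x)+t+\omega_1-\omega_0,\qquad|t|<1/10 .$$
The fiber maps at the two fixed points agree, so the family descends to the quotient. Let $c_t\in(-\frac14,\frac14)$ be a fixed point of $g+t$. Over the unglued shift, $\phi_k(\omega)=c_t+k+\omega_0$, $k=0,1$, are continuous invariant graphs.

Let $\gamma$ be continuous on the quotient, with $F_t\gamma>\gamma$, and lift it to the shift. The closed set $Y=\{\gamma\ge\phi_k\}$ satisfies
$$\sigma^{-1}Y\subset\{\gamma>\phi_k\}\subset\operatorname{int}Y.$$
By ergodicity and full support, $Y$ is empty or is the whole shift. So $\gamma$ and $F_t\gamma$ lie strictly on one common side of each $\phi_k$. The same holds if $F_t\gamma<\gamma$.

If $\gamma$ witnessed the drift of a point between $\phi_0$ and $\phi_1$, we would have $\phi_0<\gamma<\phi_1$ everywhere. This gives $\gamma(0^\infty)<c_t+1<\gamma(1^\infty)$, which is impossible on the quotient. Hence, for every $t$, the anchored set contains a strip of positive measure. Theorem E(2) gives the corrected statement.
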